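\documentclass[twoside,10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\stp}{\mathsf{stop}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\nw}{\mathrm{new}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}\\}
\newcommand{\qed}{\begin{flushright}{\bf q.e.d.}\end{flushright}}

\begin{document}

\title{Undecidability of the Euclidean and the Algebraic Rank for Nonpositively Curved Square Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that neither the Euclidean nor the algebraic rank of a compact nonpositively curved square
complex can be computed. To every Turing machine we associate such a complex whose fundamental group
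is hyperbolic if the machine rejects, contains $\Z^2$ if it accepts, and has neither property if it
runs forever. It follows that hyperbolicity is undecidable for CAT(0) groups, for automatic groups
and for HNN extensions of free groups.
\end{abstract}


\section{Introduction}

The rank of a nonpositively curved space can be measured by its flat subspaces or by the abelian
subgroups of its fundamental group (see \cite[6.B]{g}, \cite{kl}). We use the two metric notions of
Foertsch and Schroeder \cite{fs} together with the algebraic one.

\begin{definition}
Let $X$ be a compact connected locally CAT(0) space with universal cover $\tilde X$.
\begin{description}
\item[a)] The {\bf Euclidean rank} $rank_E(X)$ and the {\bf Minkowski rank} $rank_M(X)$ are the largest
dimensions of a Euclidean, respectively a normed, space that embeds isometrically in $\tilde X$.
\item[b)] The {\bf algebraic rank} $rank_A(X)$ is the largest $n$ such that $\pi_1(X)$ contains $\Z^n$.
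\end{description}
\end{definition}

One has $rank_A\le rank_E=rank_M$, and $\pi_1(X)$ is hyperbolic if and only if $rank_E(X)\le 1$
(\cite{bh}, II.7.1, II.1.14 and III.H.1.5). The behaviour of these ranks under products is settled by the
additivity theorem of \cite{fs}. We ask whether the rank of a given space can be determined at all.

Hyperbolicity of a finitely presented group is undecidable by the Adian--Rabin theorem. That theorem
rests on unsolvable word problems and says nothing in nonpositive curvature. On the other hand there
is a procedure that terminates precisely on the hyperbolic groups \cite{p}, and in a torsion free CAT(0)
group one can search for a subgroup $\Z^2$ at the same time. This decides hyperbolicity in every
class where a flat forces a periodic flat, such as analytic manifolds \cite{bs} or cube complexes with a
factor system \cite{ah}. Martelli \cite{m} found a four-dimensional space with a flat and no periodic
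flat, so this method has limits. We prove that no method works, already in dimension two.

\begin{theorem} \label{main}
There is an algorithm which assigns to every Turing machine $T$ a finite connected nonpositively
curved square complex $X_T$ with the following properties. If $T$, started on the empty tape,
\begin{description}
\item[i)] rejects, then $rank_E(X_T)=1$ and $rank_A(X_T)=1$;
\item[ii)] runs forever, then $rank_E(X_T)=2$ and $rank_A(X_T)=1$;
\item[iii)] accepts, then $rank_E(X_T)=2$ and $rank_A(X_T)=2$.
\end{description}
\end{theorem}

Case ii) cannot be avoided in a theorem of this kind, by the argument above. We obtain:

\begin{corollary} \label{corcomplex}
For finite connected nonpositively curved square complexes $X$ it is undecidable whether $\pi_1(X)$ is
hyperbolic, even if it is known to contain no $\Z^2$. It is also undecidable whether $\pi_1(X)$ contains
$\Z^2$. In fact no decidable class of such complexes includes all those with hyperbolic group and
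excludes all those whose group contains $\Z^2$.
\end{corollary}

Since square complexes are very special, the result passes to other familiar classes.

\begin{corollary} \label{corgroups}
Hyperbolicity and the existence of a subgroup $\Z^2$ are undecidable for
\begin{description}
\item[a)] finite $C(4)$-$T(4)$ presentations,
\item[b)] automatic groups, given with an automatic structure,
\item[c)] HNN extensions of finitely generated free groups along finitely generated subgroups.
\end{description}
\end{corollary}

Together with the additivity theorem it also excludes approximations.

\begin{corollary} \label{corproducts}
No algorithm computes the Euclidean rank of finite nonpositively curved cube complexes up to a
bounded additive error.
\end{corollary}

For Wang tiles the analogues of these statements are the theorems of Berger \cite{b} and of Gurevich and
Koryakov \cite{gk}. Kari and Papasoglu \cite{kp} related them to nonpositive curvature. They observed that a
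tile set in which any two adjacent sides determine the tile gives a nonpositively curved square complex,
and they found an aperiodic set of this kind. Lukkarila \cite{l} proved that the tiling problem is
undecidable for such sets. This does not settle our question, because a flat of the complex may be
folded along lines and then uses mirror images of the tiles (compare \cite[Section 3.2]{bk}).

We build a complex that simulates itself on a larger scale. The idea of self-simulation is taken from
the tile sets of Durand, Romashchenko and Shen \cite{drs}. Their wires and computation zones are not
available here, since two independent wires that cross produce a folded torus. Instead we store each piece of
information everywhere outside some rectangles, arranged so that a flat cannot fold on the small
scale (sections \ref{bricks}--\ref{decoding}). A square then holds a bounded amount of information on every scale,
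too little for a computation. We therefore write the computation across the scales, one symbol per
scale, and compare distant scales by means of counters (section \ref{towers}).


\section{Flats in Square Complexes} \label{flats}

Throughout we put
\begin{displaymath}
L=20000, \qquad M=10L .
\end{displaymath}
The plane $\R^2$ carries its tiling by unit squares, and distances in it refer to the maximum norm.

We consider finite square complexes $X$ with a combinatorial map to $\R^2/L\Z^2$, called the
{\it position}. The edges of $X$ are then horizontal or vertical, and the links are bipartite. By the link
condition \cite[II.5]{bh}, $X$ is nonpositively curved as soon as
\begin{description}
\item[(D)] a square of $X$ is determined by any two of its adjacent sides.
\end{description}
This property passes to subcomplexes. Let $X^+$ be obtained from $X$ by adding a new vertex, a loop at
this vertex, and an edge from it to each component of $X$. Under (D) all ranks of $X^+$ are $1$ or $2$.

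A {\it plane} in $X$ is a combinatorial map $f:\R^2\to X$ which sends horizontal edges to horizontal edges and
gives different images to any two squares with a common side. Its position lifts to a map
\begin{displaymath}
\Phi:\R^2\to\R^2,\qquad \Phi(x,y)=\big(\varphi(x),\psi(y)\big),
\end{displaymath}
unique up to adding an element of $L\Z^2$, where $\varphi$ and $\psi$ have slope $\pm1$ between consecutive
integers. A line along which one of these slopes changes is a {\it fold} of $f$. If there is none, $f$ is
{\it unfolded}, and we reflect the coordinates so that $\Phi$ is a translation. A {\it period} of $f$ is a
vector $t\in\Z^2\setminus\{0\}$ with $f(\cdot+t)=f$.

\begin{lemma} \label{planes}
Let $X$ satisfy (D).
\begin{description}
\item[i)] If $rank_E(X^+)=2$, then $X$ has a plane. If $rank_A(X^+)=2$, then it has a plane with a period.
\item[ii)] If $X$ has an unfolded plane, then $rank_E(X^+)=2$. If this plane has two independent periods,
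then $rank_A(X^+)=2$.
\end{description}
\end{lemma}

\pf{Lemma \ref{planes}}
By invariance of domain, a two-dimensional flat in the universal cover contains every open square that it meets.
It is therefore a union of squares, tiled in the standard way, and it projects to a plane in $X$. A subgroup $\Z^2$
acts by translations on some flat \cite[II.7.1]{bh}. This proves i).

An unfolded plane maps each link onto an embedded $4$-cycle. In a simple bipartite graph this cycle has no
chord, so the plane is a local isometry. Now ii) follows from \cite[II.4.14]{bh}.
\qed


\section{Towers of Rows} \label{towers}

In this section we translate the halting problem into a one-dimensional problem about scales.

A {\it transducer} consists of
\begin{itemize}
\item a finite set $\Lambda$ of {\it letters}, a letter $\stp$ and a subset
$\Lambda_0\subset\Lambda\setminus\{\stp\}$,
\item a finite set $Q$ of {\it states} and an injective partial map $t_\xi:Q\to Q$ for each letter $\xi$,
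\item letters $\nw(q)$ for $q\in Q$, and $\out(\xi,q)$ for $q$ in the domain of $t_\xi$, all different from $\stp$.
\end{itemize}
A {\it row} is a map $R:\Z\to\Lambda$. A row $R'$ is {\it derived} from $R$ if there are states $q_n$,
$n\in\Z$, with
\begin{displaymath}
q_{n+1}=t_{R(n)}(q_n),\qquad R'(Mn)=\out\big(R(n),q_n\big),
\end{displaymath}
and $R'(x)=\nw(q_n)$ for $M(n-1)<x<Mn$. A {\it tower} is a sequence of rows $R_0,R_1,\dots$ such that
$R_0$ takes values in $\Lambda_0$ and each $R_j$ is a translate of a row derived from $R_{j+1}$. The
sequence is either infinite, or it ends with the constant row $\stp$.

\begin{proposition} \label{proptower}
From a Turing machine $T$ one can compute a transducer which has no tower if $T$ rejects, an
infinite but no finite tower if $T$ runs forever, and a finite tower if $T$ accepts.
\end{proposition}

We first put the machine into a convenient form. Suppose we are given a finite alphabet $A$ with an
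initial element and a set of final elements, and a relation $\rho\subset A^3$. A {\it run} is a finite or infinite
sequence of words $W_k=W_k(0)\cdots W_k(k)$, where $W_0$ is the initial element and
\begin{equation} \label{run}
\big(W_k(k-i),\,W_{k+1}(i),\,W_{k+1}(i+1)\big)\in\rho\qquad\mbox{for } 0\le i\le k .
\end{equation}
A finite run is {\it accepting} if its last word ends with a final element.

\begin{lemma} \label{runs}
From $T$ one can compute such data so that there is an accepting run if and only if $T$ accepts, and an
infinite run if and only if $T$ does not reject.
\end{lemma}

\pf{Lemma \ref{runs}}
This is the usual encoding of a space-time diagram. We may assume that the tape is indexed by $x\ge0$ and that
an accepting machine stays forever at $x=0$ in its accepting state. Let $D(x,t)$ be the content of cell $x$ at
time $t$, including the state if the head is there, and put $D(-1,t)=\#$. Then
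\begin{displaymath}
D(x,t+1)=g\big(D(x-1,t),D(x,t),D(x+1,t)\big)
\end{displaymath}
for some function $g$. At $(x,t)$ we record $D(x-1,t)$, $D(x,t)$, the parity of $x+t$, and whether $x=0$ and
whether $t=0$. Let $A$ consist of all records of this format that do not show the rejecting state. The initial
element is the record at $(0,0)$, and the final elements are those showing the accepting state.

The relation $\rho$ says that three elements fit as the records at $(x,t)$, $(x,t+1)$ and $(x+1,t)$: they
agree in their overlapping entries, flags and parities, they obey $g$, and they show $\#$ at $x=-1$ and blanks on
the initial tape. The last two elements are listed in this order if $x+t$ is even, and in the opposite order
otherwise. By induction on $k$, the word $W_k$ of a run lists the true records on the line $x+t=k$, by increasing
$t$ for even $k$ and by increasing $x$ for odd $k$. Conversely these words form a run for as long as the rejecting
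state does not appear.
\qed

\pf{Proposition \ref{proptower}}
A {\it symbol} is a pair $\sigma=(\alpha,\epsilon)\in A\times\{0,1\}$, where $\epsilon=1$ will mark the end of a
word. A {\it message} is an element of $A^2\cup\{\infty,*\}$. The letters are the triples $(\sigma,m,c)$ with
$\sigma$ a symbol, $m$ a message, and $c$, the {\it carry}, a message or the empty value $-$. There is one more
letter, $\stp=(\diamond,*,-)$. The set $\Lambda_0$ consists of the letters with $\alpha$ initial, $\epsilon=1$ and
$c\notin A^2$.

A state is a triple $q=(\sigma,\sigma',d)$. Here $\sigma=(\alpha,\epsilon)$ is a symbol, $d\in\Z/M$ is a
{\it digit}, and $\sigma'$ is a symbol $(\alpha',\epsilon')$ or $\diamond$. We allow $\sigma'=\diamond$ only if
$\epsilon=1$ and $\alpha$ is final. Put
\begin{displaymath}
\nw(q)=(\sigma,\infty,-)\ \mbox{ if }\epsilon=1,\qquad
\nw(q)=\big(\sigma,(\alpha,\alpha'),-\big)\ \mbox{ if }\epsilon=0 .
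\end{displaymath}
The state $q$ can only read letters of the form $\xi=(\sigma',m,c)$. It does so in two steps.
\begin{description}
\item[(1)] If $\epsilon=1$, require $c\notin A^2$ and then replace $(m,c)$ by $(\infty,m)$.
\item[(2)] If now $c\ne-$, increase $d$ by one. If in that case the new digit is not $0$, the carry {\it stops}:
require that $c=*$ or that $c=(\beta,\beta')$ with $(\alpha,\beta,\beta')\in\rho$, and replace $c$ by $-$.
\end{description}
If the requirements are met, $t_\xi(q)$ is the resulting state and $\out(\xi,q)$ is the resulting triple
$(\sigma,m,c)$. Whether $d$ is increased does not depend on $d$, so $t_\xi$ is injective. By Lemma \ref{runs} it
remains to show that infinite towers exist exactly when infinite runs do, and finite towers exactly when
accepting runs do.

Consider a tower. All letters of $R_j$ have the same symbol $(\alpha_j,\epsilon_j)$, unless $R_j$ is the last
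row of a finite tower. We regard the places of $R_{j+1}$ as a progression of step $M$ among those of $R_j$, and
we call the largest $j$ for which a place belongs to $R_j$ its {\it height}. At most one place has infinite
height. Cut the sequence $\alpha_0\alpha_1\cdots$ into words after each $j$ with $\epsilon_j=1$. The first word
is the initial element.

Suppose that $\alpha_{n-l}\cdots\alpha_{n-1}$ is one of the words and that $R_n$ is not the row $\stp$. The
digits used to derive $R_{n-1},\dots,R_{n-l}$ form, in this order and beginning with the least significant one, a
counter modulo $M^l$. It increases by one at each place of $R_n$ and nowhere else. Number the places of $R_n$
consecutively so that the counter passes from $x-1$ to $x$ at the place $x$. The message $m_x$ of $R_n(x)$ enters
the counter as the carry, and $m_x\ne*$ because $*$ is the message of $\stp$ only. If $M^l$ does not divide $x$,
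the carry stops, so $m_x\in A^2$. If $M^l$ divides $x$, it survives into $R_{n-l}$. Then $m_x=\infty$, by step (1)
on the next lower level or by the definition of $\Lambda_0$. Hence
\begin{equation} \label{overflow}
m_x=\infty\quad\Longleftrightarrow\quad x\in M^l\Z .
\end{equation}

Let $N\ge n$ be minimal with $\epsilon_N=1$, and $N=\infty$ if there is no such index. A place of $R_n$ of height
$j<N$ has the message $(\alpha_j,\alpha_{j+1})$. So $N$ is finite by (\ref{overflow}), and the places with message
$\infty$ are those of $R_N$. They form a progression of step $M^{N-n}$, whence $N=n+l$. Thus the next word has
length $l+1$, and for $i\le l$ the places of $R_{n+i}$ are those in $M^i\Z$. For $i<l$ the place $x=M^i$ therefore
has height $n+i$, and its carry stops at the digit of $R_{n-1-i}$. This gives
\begin{displaymath}
(\alpha_{n-1-i},\alpha_{n+i},\alpha_{n+i+1})\in\rho ,
\end{displaymath}
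which is (\ref{run}). The words therefore form a run. It is infinite if the tower is, and accepting otherwise.

Conversely, write the words of an infinite or accepting run one after another as $\alpha_0\alpha_1\cdots$, and let
$\epsilon_j$ mark their ends. If the run is finite, put the row $\stp$ above the last level. We index $R_j$ by
$M^j\Z$. Let the word containing $\alpha_j$ end with $\alpha_{n-1}$. The letter of $R_j$ at $x$ has the symbol
$(\alpha_j,\epsilon_j)$. Its message is $\infty$ if $M^{n-1}$ divides $x$, and otherwise it is
$(\alpha_i,\alpha_{i+1})$, where $M^i$ is the largest power of $M$ dividing $x$. Its carry is the message of
$R_n$ at $x$ if $M^{2n-j}$ divides $x$, and $-$ otherwise. With the digit
\begin{displaymath}
\lfloor x/M^{2n-1-j}\rfloor \bmod M
\end{displaymath}
to the right of $x$, this is the counter described above. The requirements in (2) are the relations (\ref{run}).
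Those in (1) and in $\Lambda_0$ hold because the lengths of consecutive words differ by one. So the rows form a
tower.
\qed


\section{Bricks and Patches} \label{bricks}

The translates under $4\Z^2$ of the four {\it tiles}
\begin{displaymath}
[-1,1]\times[-2,2],\quad [1,3]\times[-1,1],\quad [1,2]\times[1,3],\quad [2,3]\times[1,3]
\end{displaymath}
tile the plane. Their images under the dilation by $1000$ are called {\it bricks}. There are $100$ orbits of
bricks under $L\Z^2$. We number them and call the number $\kappa(B)\in\{1,\dots,100\}$ the {\it class} of $B$.
The {\it patch} $U(B)$ is the open rectangle obtained by moving each side of $B$ outward by $\kappa(B)$. An
{\it $L$-line} is a line $x=c$ or $y=c$ with $c\in L\Z$, and {\it $M$-lines} are defined likewise.

For $u\in\Z^2$ let $B(u)$ be the brick containing $u+[0,1]^2$. Let $v(u)\in\Z^2$ be obtained by rounding both
coordinates of $u/M$, with halves rounded up. For a brick $B$ put
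\begin{displaymath}
V_1(B)=\{v\in\Z^2 \mid d(Mv,B)\le 6L\},\qquad V_2(B)=\{v\in\Z^2 \mid d(Mv,B)\le 7L\}.
\end{displaymath}
The following facts are immediate from the sizes involved.
\begin{description}
\item[(B1)] Different patches of the same class are more than $15000$ apart. The line through a side of a patch
determines its class, so a unit edge lies on the boundary of at most one patch. The sides of bricks and patches
have distance at least $900$ from all parallel $L$-lines.
\item[(B2)] Bricks at distance less than $1000$ intersect. If $B$ and $B'$ intersect, then
$V_1(B')\subset V_2(B)$. If $d(u,B)\le1000$, then $v(u)\in V_1(B)$.
\item[(B3)] $V_2(B)$ is the set of corners of a cell (a vertex, edge or square) of $\R^2$. If $U(B)$ meets $MC$
for a closed cell $C$, then $V_2(B)$ consists of corners of $C$.
\end{description}

Let $P$ be a nondegenerate rectangle with integer corners. A side of $P$ is {\it blocked} if each of its unit
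edges lies on the boundary of a patch situated on the side facing away from $P$. By (B1) a blocked side is
contained in a side of a single patch. The tiles were chosen for the sake of the following

\begin{lemma} \label{rectangle}
There is no rectangle $P$ of width and height less than $L$ each of whose sides is blocked or lies on an $L$-line.
\end{lemma}

\pf{Lemma \ref{rectangle}}
Otherwise at least one horizontal and one vertical side are blocked. Divide all coordinates by $1000$ and round
them to the nearest integer. This moves the blocked sides outward and fixes the others, and it turns patches into tiles. We
get a nondegenerate rectangle $P'$. Each of its blocked sides is contained in a side of a single tile lying
outside $P'$, and its other sides have their coordinate in $4\Z$. As a horizontal side is blocked, we may assume
after a translation in $4\Z^2$ that $P'$ lies in one of the columns $[-1,1]\times\R$ and $[1,3]\times\R$.

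In the first column both horizontal sides have even height. A blocked vertical side then has a point of odd
height in its interior. It lies in a side of a tile of a neighbouring column, and these sides have no such point.

In the second column both vertical sides are blocked. One of them lies on the boundary of the column, and so in a
side of a tile of height $4$. After a translation $P'\subset[1,3]\times[-2,2]$. The horizontal sides have odd
height or height $0$, so $P'\subset[1,3]\times[-1,1]$. No vertical side of a tile runs through the interior of this
square, hence $P'$ has width $2$. But the tiles directly above and below the square have width $1$. So no horizontal
side is blocked, a contradiction.
\qed


\section{A Self-Simulating Complex I} \label{construction}

We fix a transducer. This section and the next are devoted to

\begin{proposition} \label{propcomplex}
From the transducer one can compute a square complex $X$ satisfying (D) with the following properties.
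\begin{description}
\item[i)] If there is a tower, then $X$ has an unfolded plane. If there is a finite tower, then it has one with two
independent periods.
\item[ii)] If $X$ has a plane, then there is a tower. If it has a plane with a period, then there is a finite tower.
\end{description}
\end{proposition}

A square will carry a list of values, and a block of $M\times M$ squares will represent one square. The block
repeats the list of that square everywhere, except that on each patch one entry is overwritten by a description of
the surroundings. We begin with the finite sets from which the labels are drawn.

\medskip\noindent{\bf Pictures.}
A {\it slot} is a pair $k=(i,\kappa)\in\{1,\dots,53\}\times\{1,\dots,100\}$, and $\kappa$ is its class. A {\it cut} on
a unit edge is a triple of slots $(k,k',k'')$ with $k\notin\{k',k''\}$, together with a choice of one of the two
sides of the edge, the {\it inner} side. The cut {\it removes} $k$.

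A {\it picture} $\theta$ consists of a position in $(\Z/L)^2$, a slot $h(\theta)$, a letter $\xi(\theta)$, and at
most one cut on each of the four unit edges at a vertex, subject to the conditions
\begin{description}
\item[(P1)] none of the cuts removes $h(\theta)$,
\item[(P2)] if the cuts on two perpendicular edges remove the same slot, then the square spanned by these edges
is on the inner side of both.
\end{description}
A picture {\it mentions} $h(\theta)$ and the slots in its cuts, at most $13$ slots in all.

Let $V$ be the set of corners of a cell of $\R^2$. A {\it family} $\omega$ on $V$ assigns to each $v\in V$ a
picture $\theta(v)$ of position $v\bmod L$, with letter $\xi(v)$, and a state $q(v)$ in the domain of $t_{\xi(v)}$.
We require that $\xi(v)$ and $q(v)$ depend only on the first coordinate $v_1$, and that
$q(v')=t_{\xi(v)}(q(v))$ if $v'_1=v_1+1$.

\medskip\noindent{\bf Fine pictures.}
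Let $\omega$ be a family on $V$. For a brick $B$ with $V_1(B)\subset V$, let $k(B)$ be the first slot of class
$\kappa(B)$ that is mentioned by no $\theta(v)$ with $v\in V_1(B)$. It exists because $4\cdot13<53$. By (B2),
\begin{equation} \label{avoid}
k(B)\ \mbox{ is not mentioned by }\ \theta(v(u))\ \mbox{ if }\ d(u,B)\le1000 .
\end{equation}
Let $e$ be a unit edge and $u_e$ its left or lower endpoint.
\begin{itemize}
\item If $e\subset\partial U(B)$, we give $e$ the cut $\big(k(B),\,k(B(u_e)),\,h(\theta(v(u_e)))\big)$, whose inner side
is that of $U(B)$. The first slot differs from the second by its class, and from the third by (\ref{avoid}).
\item If $e\subset ME$ for a unit edge $E$, we give $e$ the cut, if any, that $\theta(v(u_e))$ puts on $E$.
\item All other edges get no cut.
\end{itemize}
The {\it fine picture} $\theta^\omega(u)$ at $u\in\Z^2$ consists of the position $u\bmod L$, the slot $k(B(u))$, these
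cuts, and the following letter, where $v=v(u)$:
\begin{displaymath}
\begin{cases}
\nw(q(v)) & \mbox{if } u_1<Mv_1,\\
\out(\xi(v),q(v)) & \mbox{if } u_1=Mv_1,\\
\nw\big(t_{\xi(v)}(q(v))\big) & \mbox{if } u_1>Mv_1 .
\end{cases}
\end{displaymath}
If $d(u,B)\le1$ and $V_2(B)\subset V$, then by (B2) the fine picture at $u$ is defined and depends only on
$\omega|_{V_2(B)}$. By (B1) and (\ref{avoid}),
\begin{equation} \label{uncut}
\mbox{no cut on an edge at a point of } U(B) \mbox{ removes } k(B).
\end{equation}
In particular (P1) holds. If two perpendicular edges at $u$ remove the same slot, then for the same reasons they
either form a corner of a patch, or $u=Mv$ and both cuts are copied from $\theta(v)$. So (P2) holds as well.

\medskip\noindent{\bf Controls.}
A {\it control} is a pair $a=(B,\omega)$, where $B$ is a brick and $\omega$ a family on $V_2(B)$. We identify
$(B,\omega)$ with $(B+Mt,\omega(\cdot-t))$ for $t\in L\Z^2$, so there are finitely many controls. The class of $a$ is
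$\kappa(B)$. For $p\in(\Z/L)^2$ put
\begin{displaymath}
\Pi(a,p)=\theta^\omega(u)\qquad\mbox{if } u\equiv p\pmod L \mbox{ and } d(u,B)\le1 .
\end{displaymath}
There is at most one such $u$, and $\Pi(a,p)$ is undefined if there is none. We also use an extra value $\bot$. The picture
$\Pi(\bot,p)$ has position $p$, slot $(1,1)$, letter $\stp$ and no cuts. An equation involving $\Pi$ always includes
the statement that it is defined.

Let $c$ be a control or $\bot$. A triple $(a,a',c)$ is {\it correct} if $a$ and $a'$ are controls with representatives
$(B,\omega)$ and $(B',\omega')$ such that $B\cap B'\ne\emptyset$, the families $\omega$ and $\omega'$ agree where both are
defined, and the pictures of $\omega$ satisfy
\begin{displaymath}
\theta(v)=\Pi(c,\,v\bmod L)\qquad\forall\,v\in V_2(B).
\end{displaymath}
We note that
\begin{equation} \label{unique}
\mbox{in a correct triple, } a \mbox{ is determined by its class, } a' \mbox{ and } c .
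\end{equation}
Indeed, at most one brick of a given class meets $B'$, and $c$ determines the pictures of $\omega$. The domains of $\omega$
and $\omega'$ intersect by (B2). One state of $\omega$ determines the others, because the maps $t_\xi$ are injective.

\medskip\noindent{\bf The complex.}
A {\it content} $w$ assigns to each slot either $\bot$ or a control of the class of that slot. A {\it square} of the complex
$Y$ consists of a unit square of $\R^2/L\Z^2$, a picture $\theta_u$ at each of its corners $u$, and a content $w$, such that
\begin{description}
\item[(S1)] $\theta_{u'}=\Pi\big(w(h(\theta_u)),u'\big)$ for all corners $u,u'$,
\item[(S2)] if the square is on the inner side of a cut $(k,k',k'')$ on one of its sides, then
$\big(w(k),w(k'),w(k'')\big)$ is correct.
\end{description}
By (S1) the two ends of a side agree about its cut, and the two ends of a vertical side have the same letter.

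We label a side by its two pictures and by the restriction of $w$ to the slots not removed on this side. We label a corner
by its picture and by the restriction of $w$ to the slots removed by no cut of this picture. The complex $Y$ is obtained
from its squares by identifying sides, and corners, with equal labels. Let $X\subset Y$ be the union of the squares all of
whose letters lie in $\Lambda_0$. Both complexes are finite and computable from the transducer.

The {\it value} of a vertex $y$ of $Y$ with picture $\theta$ is $a(y)=w(h(\theta))$. By (P1) it is part of the label of $y$.

\begin{lemma} \label{npc}
If two different squares of $Y$ have the same position and share a side, then this side carries a cut, and the squares are
not on its inner side. The complex $Y$ satisfies (D).
\end{lemma}

\pf{Lemma \ref{npc}}
By (S1) the value of a common vertex determines all the pictures of both squares. So their contents differ, necessarily in
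the slot removed on the common side and in no other. By (S2) and (\ref{unique}) this is impossible on the inner side.
If the squares share two adjacent sides, then both sides remove this slot, and (P2) gives a contradiction.
\qed

\noindent{\bf Blocks.}
Let $S\subset\R^2$ be a unit square, $\omega=(\theta,q)$ a family on its corners, and $w$ a content. The {\it block} of
$(\omega,w)$ has an {\it entry} at each unit square $s\subset MS$. It consists of the fine pictures at the corners of $s$ and of
the content
\begin{displaymath}
w_s(k)=\begin{cases}
\big(B,\omega|_{V_2(B)}\big) & \mbox{if } s\subset\overline{U(B)} \mbox{ and } k=k(B),\\
w(k) & \mbox{if there is no such brick } B .
\end{cases}
\end{displaymath}
This is well defined by (B1) and (B3).

\begin{lemma} \label{block}
\begin{description}
\item[i)] Every entry satisfies (S1). All entries are squares of $Y$ if and only if $(\theta,w)$ is a square of $Y$. In this
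case they form a combinatorial map $MS\to Y$.
\item[ii)] Let two such blocks be given over squares $S$ and $S'$, possibly equal, with a common side $E$, and let their
families agree at the ends of $E$. Then the two maps agree on $ME$ if and only if the squares $(\theta,w)$ and
$(\theta',w')$ have the same side over $E$.
\end{description}
\end{lemma}

\pf{Lemma \ref{block}}
i) If $u$ is a corner of $s$, then $s\subset\overline{U(B(u))}$. So the slot $k(B(u))$ contains the control of $B(u)$, and (S1)
is the definition of $\Pi$.

Let $s$ be on the inner side of an edge $e\subset\partial U(B)$, and put $v=v(u_e)$. The first two slots of the cut contain
the controls of the intersecting bricks $B$ and $B(u_e)$. By (\ref{avoid}) the third contains $w(h(\theta(v)))$. So (S2) at
$e$ says that
\begin{displaymath}
\theta(v')=\Pi\big(w(h(\theta(v))),\,v'\bmod L\big)\qquad\forall\,v'\in V_2(B).
\end{displaymath}
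Every pair $v,v'$ of corners of $S$ occurs here: choose a patch whose closure lies in the open quarter of $MS$ at $Mv$ and
within distance $L$ of the centre. Hence these conditions together are equivalent to (S1) for $(\theta,w)$.

Assume that they hold. For a side $E$ of $S$, all edges of $ME$ then carry the cut of $E$, if there is one. By (\ref{avoid})
its three slots are not overwritten along $ME$. So (S2) along $ME$ is equivalent to (S2) at $E$. Finally, the contents of two
adjacent entries differ at most in the slot removed on their common side, so the entries fit together.

ii) By (B3) the fine pictures along $ME$, and the slots and controls of the patches meeting $ME$, depend only on the family
at the ends of $E$. By (B1) each slot $k$ escapes overwriting on some edge of $ME$. So the maps agree on $ME$ if and only if
$w(k)=w'(k)$ for all slots $k$ not removed on $E$.
\qed

\pf{Proposition \ref{propcomplex} i)}
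By Lemma \ref{npc}, $X$ satisfies (D). Let $f$ be a position preserving combinatorial map from $\R^2$, or from a rectangle,
to $Y$. Suppose that its letters are given by a row $R$, and let $R'$ be derived from $R$ with the states $q_n$. These states
turn the pictures of each square into a family. By Lemma \ref{block} the blocks fit together to a position preserving
combinatorial map on the domain dilated by $M$, whose letters are given by $R'$. We call this step {\it substitution}. When
only finitely many rows of a tower are used, we may translate them so that each is derived from the next.

Let $R_0,\dots,R_n$ be a finite tower. The pictures $\Pi(\bot,p)$ and the content $w\equiv\bot$ define an $L\Z^2$-periodic
unfolded plane with the row $R_n$. After $n$ substitutions we have an unfolded plane in $X$. A sequence of states along a
periodic row is periodic, because $Q$ is finite and the maps $t_\xi$ are injective. So each substitution preserves the existence
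of two independent periods.

Now let the tower be infinite, and fix $n$. On the corners of $[0,1]^2$ choose a family without cuts, with the letters of
$R_{n+1}$ and the states used to derive $R_n$. Consider its block with $w\equiv\bot$. The entry at $[500,501]^2$ satisfies
(S1) and has no cuts. It is therefore a square of $Y$, and its letters are given by $R_n$. After $n$ substitutions we have a
position preserving combinatorial map from a square of side $M^n$ to $X$. As $X$ is finite and $n$ is arbitrary, a diagonal
argument gives an unfolded plane in $X$.
\qed


\section{A Self-Simulating Complex II} \label{decoding}

We now show that every plane in $Y$, folded or not, is either trivial or made of blocks.

Fine pictures never have the letter $\stp$. So by (S1) the values at the corners of a square are either all $\bot$ or all
controls, and the same holds for a plane. We call a plane {\it trivial} if its values are $\bot$. Its letters are then $\stp$.
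It has no cuts, so it is unfolded by Lemma \ref{npc}.

\begin{proposition} \label{propdecode}
Let $f$ be a nontrivial plane in $Y$. After a translation of $f$ there is a plane $f_1$ in $Y$ with the following properties.
\begin{description}
\item[i)] The folds of $f$ are the images of the folds of $f_1$ under the dilation by $M$.
\item[ii)] Every period of $f$ is $M$ times a period of $f_1$.
\item[iii)] If $f$ is unfolded, then its row of letters is derived from that of $f_1$.
\end{description}
\end{proposition}

Let $\Phi=(\varphi,\psi)$ be a lift of the position of $f$, and write $a(z)$ for the value of $f(z)$. We need two lemmata.

\begin{lemma} \label{folds}
$\Phi$ maps every fold of $f$ into an $L$-line.
\end{lemma}

\begin{lemma} \label{controls}
$\Phi$ can be chosen such that for each $z\in\Z^2$ the control $a(z)$ has a representative with the brick $B(\Phi(z))$.
For adjacent vertices, the families of these representatives agree where both are defined.
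\end{lemma}

\pf{Lemma \ref{folds}}
Suppose that $\varphi$ changes slope at $x_0$ and $\varphi(x_0)\notin L\Z$. The two squares at any edge of this fold have
different images with the same position. By Lemma \ref{npc} the edge carries a cut, and they are not on its inner side. All
pictures of $f$ are fine pictures. So $\Phi$ maps the edge into the boundary of a patch, and the two squares to the outside of
this patch. By (B1) the whole segment $\{\varphi(x_0)\}\times\psi(\R)$ lies in a side of one patch. Thus $J=\psi(\R)$ is a compact
interval of length less than $L$.

Now $\psi$ changes slope where it attains the ends of $J$, and one of these ends is not in $L\Z$. By the same argument
$I=\varphi(\R)$ is a compact interval of length less than $L$. Each side of $I\times J$ is then the image of a fold, so it is blocked
or lies on an $L$-line. This contradicts Lemma \ref{rectangle}. Horizontal folds are treated in the same way.
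\qed

\pf{Lemma \ref{controls}}
By (S1) the picture at $z$ is $\theta^\omega(u)$, where $a(z)=(B,\omega)$, $u\equiv\Phi(z)\pmod L$ and $d(u,B)\le1$. The control
$a(z)$ is stored in the slot $k(B(u))$. So $B$ and $B(u)$ have the same class, and therefore $B=B(u)$. We can thus achieve the
first claim at any given vertex $z_1$ by adding an element of $L\Z^2$ to $\Phi$. It suffices to deduce both claims for a neighbour $z_0$
of $z_1$. Put $B=B(\Phi(z_0))$ and $B'=B(\Phi(z_1))$, and let $a(z_1)=(B',\omega')$. Slots and fine pictures will be computed from
$\omega'$. By (S1) the pictures at $z_0$ and $z_1$ are the fine pictures at $\Phi(z_0)$ and $\Phi(z_1)$.

If $B=B'$, then both values are read from the same slot of the same square, so they are equal.

Let $B\ne B'$. Continue the edge $z_0z_1$ to a straight path $z_0,\dots,z_n$ until $\Phi(z_n)\in\partial U(B)$. By (B1) and
Lemma \ref{folds} no fold is crossed on the way, and $B(\Phi(z_i))=B'$ for $i\ge1$. By the first case $a(z_i)=a(z_1)$ for $i\ge1$, so
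all pictures on the path are fine pictures of $\omega'$.

Choose an edge at $z_n$, perpendicular to the path, whose image $e\subset\partial U(B)$ satisfies $B(u_e)=B'$. If $\Phi$ maps the path into
an $L$-line, then either edge will do by (B1). Otherwise the path does not lie on a fold, and we can arrange $u_e=\Phi(z_n)$. The square
that contains this edge and $z_{n-1}$ is on the inner side of the cut. Its slot $k(B')$ contains $a(z_1)$. Its slot $k(B)$ contains
$a(z_0)$, since by (\ref{uncut}) this slot is not removed at $z_0,\dots,z_{n-1}$. By (S2), $a(z_0)$ has a representative $(B'',\omega)$
such that $B''$ meets $B'$ and $\omega$ agrees with $\omega'$ where both are defined. As $B''$ has the class of $B$, we get $B''=B$.
\qed

\pf{Proposition \ref{propdecode}}
Choose $\Phi$ as in Lemma \ref{controls}. Then $\Phi(z)\bmod LM$ is determined by the vertex $f(z)$. A cut on an $L$-line of a fine picture
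lies on an $M$-line. Hence by Lemmata \ref{npc} and \ref{folds} all folds are mapped into $M$-lines. After a translation of $f$ we have
$\Phi^{-1}(M\Z^2)=M\Z^2$, and $\Phi$ maps each of the large squares $MS$ isometrically onto a large square. All periods of $f$ lie in $M\Z^2$.

Let $z\in M\Z^2$ and $v=\Phi(z)/M$. For every vertex $z'$ with $d(z,z')\le7L$ the family of $a(z')$ is defined at $v$. By
Lemma \ref{controls} all these families have the same picture and the same state at $v$. We attach this picture and this state to $z$.

Consider one large square and identify it with its image $MS$ under $\Phi$. If a brick $B$ meets $MS$ and $v\in V_2(B)$, then by (B1) we have $B=B(u)$ for
a vertex $u\in MS$ with $d(u,Mv)\le7L$. Moreover the value is constant on the vertices $u\in MS$ with $B(u)=B$. So the family of this value is the
restriction of the data $\omega=(\theta,q)$ attached to the corners of $S$. The brick at the centre shows that $\omega$ is a family. It
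follows that the pictures of $f$ on $MS$ are the fine pictures $\theta^\omega(u)$.

Fix a slot $k$. In the interior of $MS$ it is removed exactly along the boundaries of the patches with $k(B)=k$. Inside such a patch its
content is therefore constant, and equal to the control of $B$. By (B1) the unit squares of $MS$ outside these patches are connected through
common sides. So the slot has a constant content $w(k)$ there. We have shown that $f$ is given on $MS$ by the block of $(\omega,w)$.

By Lemma \ref{block} the pairs $(\theta,w)$ are squares of $Y$, and they fit together to a combinatorial map $f_1:\R^2\to Y$ whose position
lifts to $\Phi(M\,\cdot)/M$. Suppose that two adjacent large squares gave the same square of $Y$. Then they are separated by a fold. Their states agree
at the two common corners, and hence at all four. So their blocks are equal, which is impossible since $f$ is a plane. Thus $f_1$ is a plane, and i) holds.
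Each square of $f_1$ is determined by the restriction of $f$ to the corresponding large square, which gives ii). If $f$ is unfolded, then the attached
states depend only on the first coordinate, and iii) is the definition of the letters of the fine pictures.
\qed

\pf{Proposition \ref{propcomplex} ii)}
Let $f_0$ be a plane in $X$. Proposition \ref{propdecode} yields planes $f_1,f_2,\dots$ in $Y$, and this sequence ends only at a trivial plane.

If it ends, then all $f_j$ are unfolded by i), and their rows form a finite tower by iii). By ii) it does end if $f_0$ has a period, because a
nonzero vector is not divisible by all powers of $M$.

If it does not end, then the distance between two parallel folds of $f_0$ is divisible by all powers of $M$. So $f_0$ has at most one fold in each
direction, and a limit of translates of $f_0$ is an unfolded plane in $X$. Starting again from this plane we obtain a tower, finite or infinite.
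\qed


\section{Ranks of Complexes, Groups and Products}

\pf{Theorem \ref{main}}
Apply Proposition \ref{propcomplex} to the transducer of Proposition \ref{proptower}, and put $X_T=X^+$. If $T$ rejects, then $X$ has no plane. If
$T$ runs forever, then $X$ has an unfolded plane, but no plane with a period. If $T$ accepts, then $X$ has an unfolded plane with two independent
periods. Lemma \ref{planes} gives the ranks.
\qed

\pf{Corollary \ref{corcomplex}}
For machines without an accepting state, $\pi_1(X_T)$ contains no $\Z^2$, and it is hyperbolic exactly if $T$ halts. The other two claims follow
because no decidable set contains all rejecting machines and no accepting one.
\qed

\pf{Corollary \ref{corgroups}}
Let $G=\pi_1(X_T)$. Neither of the two properties changes when we take the free product of $G$ with a finitely generated free group.

a) Identify all vertices of $X_T$. This adds a free factor to $G$ and gives a presentation whose relators have length four. The link is a simple
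bipartite graph, so the presentation satisfies $C(4)$ and $T(4)$.

b) The group $G$ is biautomatic \cite{nr}, and an automatic structure can be computed from a presentation of an automatic group \cite[Chapter 5]{e}.

c) Call the edges of $X^+\setminus X$ horizontal. Then $X_T$ is a graph of graphs. The vertex spaces consist of vertices and vertical edges, and the edge
spaces consist of midpoints of horizontal edges and vertical midlines of squares. The attaching maps are immersions by (D). So, up to a free factor, $G$ is
\begin{displaymath}
\big\langle F,\,t_1,\dots,t_s \ \big|\ t_i\,c\,t_i^{-1}=\phi_i(c),\ c\in C_i\big\rangle ,
\end{displaymath}
where $F$ is free of finite rank and the $\phi_i:C_i\to F$ are embeddings of finitely generated subgroups. Add free generators $t,x_1,\dots,x_s$, and replace
$t_i$ by $y_i=t\,x_i\,t_i^{-1}$. The relations become
\begin{displaymath}
t\,(x_i\,c\,x_i^{-1})\,t^{-1}=y_i\,\phi_i(c)\,y_i^{-1}.
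\end{displaymath}
The subgroups $x_iC_ix_i^{-1}$ generate their free product, and so do the $y_i\phi_i(C_i)y_i^{-1}$. We have thus computed a single HNN extension of the free
group $F*\langle x_1,y_1,\dots,x_s,y_s\rangle$.
\qed

\pf{Corollary \ref{corproducts}}
The Minkowski rank is additive for metric products \cite{fs}, and here it equals the Euclidean rank. So the cube complex $(X_T)^n$ has Euclidean rank $n$ if
$T$ rejects, and $2n$ otherwise. An algorithm with error at most $C$ would distinguish these cases for $n>2C$.
\qed


\end{document}
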